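\documentclass[a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{OP}{Open Problem}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\newcommand{\cle}{\mathrm{CLE}}
\newcommand{\sle}{\mathrm{SLE}}
\newcommand{\CR}{\mathrm{CR}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Err}{\mathrm{Err}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title[Four-state Potts correlations and tau functions]{The critical four-state Potts correlations are sums of isomonodromic tau functions}
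\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The loops of the critical four-state Potts model converge to the nested $\cle_4$, and its spin correlations converge to conformally covariant functions. We compute all of these functions in a simply connected domain, for fixed and for free boundary conditions. Each one is a finite signed sum of isomonodromic tau functions with quaternionic monodromy.

This follows from an identity for $\cle_4$. Give each loop half the trace of its holonomy in a flat $\SU(2)$ connection with punctures. If no local monodromy equals $-\mathrm{Id}$, the renormalized expectation of the product of these weights is the tau function of the connection. Dub\'edat proved such an identity for unipotent local monodromy, where nothing needs to be renormalized.

The main difficulty is that the renormalization exponents may reach or exceed the exponent $1/8$ of the $\cle_4$ gasket, so that one cannot condition on a whole generation of loops. Following an idea of Cahen, Garban and Sep\'ulveda, we explore only a thin family of loops.
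\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Context.}
Let $D$ be a Jordan domain with smooth boundary and let $D_\delta$ be its discretization in $\delta\Z^2$. The critical four-state Potts model gives each vertex a colour in $(\Z/2\Z)^2$. The weight of a colouring is $3^k$, where $k$ is the number of edges whose endpoints agree. The boundary condition is either \emph{free} or \emph{fixed} to the colour $0$. Let $\sigma^1,\sigma^2,\sigma^3$ be the non-trivial characters of $(\Z/2\Z)^2$. The joint law of the colours at $z_1,\dots,z_n$ is encoded by the correlations
\[
\big\langle \sigma^{m_1}(z_1)\cdots\sigma^{m_n}(z_n)\big\rangle_{D_\delta},\qquad m_j\in\{1,2,3\}.
\]

For the Ising model, the scaling limits of all spin correlations were computed in \cite{CHI}. For four states, conformal field theory has predicted since the 1980s that the limits are exactly computable as well: the spins should be twist fields in an orbifold of the $\SU(2)$ theory at level one \cite{Zam,Gin}. To our knowledge, the rigorous state of this problem is as follows.

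\begin{enumerate}
\item \emph{Existence of the limit.} Averous, Duminil-Copin, He, Lammers and Manolescu \cite{ADHLM} recently proved that the loops of the associated random-cluster model converge to the nested $\cle_4$. They deduced that multipoint connection probabilities have conformally covariant limits. This does not say what the limits are.

\item \emph{A single character.} If all $m_j$ are equal, the coupling of $\cle_4$ with the Gaussian free field expresses the limit as a moment of the cosine of that field; see \cite{SSV} for this mechanism. It does not give mixed correlations.

\item \emph{Few points.} Aru and Lupu \cite{AL} computed two-point functions of $\cle_4$ gaskets. For general $\cle_\kappa$, three-point functions on the sphere are obtained in \cite{ACSW}, and two-point functions in the disc in \cite{JSW,CJSW}.

\item \emph{Topological observables.} Kenyon \cite{Ken} proposed to weight each loop by the trace of its holonomy in a flat $\mathrm{SL}_2$ connection. Dub\'edat \cite{Dub} identified the expectation for $\cle_4$ with an isomonodromic tau function, for connections close to the trivial one. The smallness assumption was removed in \cite{BC,BW}. These results allow any number of punctures, but the local monodromies must be unipotent, so that small loops have weight one. They do not describe fields of positive dimension, such as spins.
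\end{enumerate}

\subsection{Main results.}
Let $D\subsetneq\C$ be simply connected, let $z_1,\dots,z_n\in D$ be distinct, and let
\[
\rho:\pi_1(D\setminus\{z_1,\dots,z_n\})\to\SU(2)
\]
be a representation. Write $e^{\pm2\pi i\theta_j}$ for the eigenvalues of the monodromy around $z_j$. We assume throughout that $0<\theta_j<1/2$; a point with $\theta_j=0$ can simply be erased. Set $\Delta_j=2\theta_j^2$.

Map $D$ to the half-plane $\HH$. There is a Fuchsian system, with poles at the images of the $z_j$ and at their conjugates, whose fundamental solution has monodromy $\rho$ and is unitary on $\R$. We write $\tau_D(z;\rho)>0$ for its Jimbo--Miwa--Ueno tau function, transported to $D$ with weights $\Delta_j$. It is normalized to be asymptotic to $\prod_j\CR_D(z_j)^{-\Delta_j}$ when the points are far apart in the hyperbolic metric. Here $\CR$ is the conformal radius. Section~\ref{s.tau} gives the construction.

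Identify $\SU(2)$ with the unit quaternions, and put $(q_1,q_2,q_3)=(\mathbf i,\mathbf j,\mathbf k)$. Choose standard generators $\gamma_1,\dots,\gamma_n$ around the points, with product homotopic to $\partial D$. Given $m_1,\dots,m_n$ and $s\in\{\pm1\}^n$, define $\rho_s$ by $\rho_s(\gamma_j)=s_jq_{m_j}$. Then $\theta_j=1/4$ and $\Delta_j=1/8$. Let $\pi_\delta$ be the expectation of $\sigma^1(0)$ in the discretized unit disc with fixed boundary.

\begin{theorem}\label{th.Potts}
Let $D$ be a smooth Jordan domain. For all $n\ge1$, all distinct $z_1,\dots,z_n\in D$ and all $m_j\in\{1,2,3\}$, as $\delta\to0$,
\begin{align*}
\pi_\delta^{-n}\Big\langle\prod_j\sigma^{m_j}(z_j)\Big\rangle^{\mathrm{fixed}}_{D_\delta}&\longrightarrow 2^{-n}\sum_{s}\tau_D(z;\rho_s),\\
\pi_\delta^{-n}\Big\langle\prod_j\sigma^{m_j}(z_j)\Big\rangle^{\mathrm{free}}_{D_\delta}&\longrightarrow \re(q_{m_1}\cdots q_{m_n})\;2^{-n}\sum_{s}s_1\cdots s_n\,\tau_D(z;\rho_s).
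\end{align*}
\end{theorem}

\begin{remark}
With free boundary, $\langle\sigma^1\sigma^2\sigma^3\rangle$ is the probability that three points lie in one cluster of the random-cluster model. For four points, with the usual notation for connection patterns,
\[
\langle\sigma^1\sigma^1\sigma^2\sigma^2\rangle=P_{12|34}+P_{1234},\qquad
\langle\sigma^1\sigma^1\sigma^1\sigma^1\rangle=P_{12|34}+P_{13|24}+P_{14|23}+P_{1234}.
\]
So the theorem determines each of these connectivities separately. The matrices $\pm q_m$ have one non-zero entry per row. For such monodromies, the tau function is expressed through theta functions, up to normalization, in \cite{Kor}.
\end{remark}

Theorem~\ref{th.Potts} uses the convergence result of the preprint \cite{ADHLM}. It is derived from the following theorem, which does not. Let $\Gamma$ be a nested $\cle_4$ in $D$, and give a loop $\ell$ the weight $\chi(\ell)=\frac12\Tr\rho(\ell)\in[-1,1]$. For $\eps=(\eps_1,\dots,\eps_n)$, let
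\[
X_\eps=\prod_{\ell\in\Gamma}\chi(\ell),
\]
where we omit the loops that surround a single point $z_j$ and have conformal radius less than $\eps_j$ seen from it. Only finitely many factors differ from one. Put $b_j=\tan(\pi\theta_j)/(\pi\theta_j)$.

\begin{theorem}\label{th.CLE}
For every $D$, $z$ and $\rho$ as above,
\[
\lim_{\eps\to0}\ \frac{\E[X_\eps]}{\prod_jb_j\eps_j^{\Delta_j}}=\tau_D(z;\rho).
\]
\end{theorem}

\subsection{Strategy of proof.}
The natural plan is to show that $\tau$, multiplied by the weights of the loops found so far, is a martingale as $\Gamma$ is explored. One would then read off its terminal value. This fails if one explores a whole generation of loops. Indeed $\tau$ grows like $\CR^{-\Delta_j}$, whereas the first loop around $z_j$ has conformal radius below $r$ with probability of order $r^{1/8}$. In the Potts case that loop even has weight zero when it surrounds $z_j$ alone: all the mass sits on the gasket.

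Cahen, Garban and Sep\'ulveda \cite{CGS} met the same obstruction when reconstructing the Ising magnetization field from $\cle_3$. Their remedy is to condition only on the loops that meet a curve. These loops approach a given point at the cost of a two-arm event, which makes the conformal-radius term integrable. For $\cle_4$ the two-arm exponent is $1/2$, and $\Delta_j<1/2$ is exactly our assumption $\theta_j<1/2$. We use their idea to cut the marked points apart, in three steps.

\begin{enumerate}
\item Unitarity gives a maximum principle for the Fuchsian system. From it we deduce uniform bounds on $\tau$, and its factorization when the points separate.
\item We explore $\Gamma$ by short runs of $\sle_4(-2)$, each started at a neck between the marked points. The local martingale is Dub\'edat's \cite{Dub}. The new point is that this thin exploration has finite moments of order $\alpha$ for the product of inverse conformal radii, for every $\alpha<1/2$.
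\item Once the points are separated, both sides of Theorem~\ref{th.CLE} factorize, and we induct on $n$.
\end{enumerate}

\subsection{A question left open.}
Our bounds use both unitarity and the presence of a boundary.

\begin{OP}
Find the set of representations in $\mathrm{SL}_2(\C)$ for which Theorem~\ref{th.CLE} holds, and prove its analogue on the sphere.
\end{OP}

\subsection{Organization of the paper.}
Section~\ref{s.prelim} recalls what we need about $\cle_4$ and treats one point. Section~\ref{s.tau} constructs the tau function, and Section~\ref{s.expl} the exploration. Theorem~\ref{th.CLE} is proved in Section~\ref{s.proof}, and Theorem~\ref{th.Potts} in Section~\ref{s.Potts}.

\section{Preliminaries}\label{s.prelim}

\subsection{Notation.}
We consider open sets $U\subset D$ that contain the marked points and have simply connected components. The representation $\rho$ restricts to each component. We write $\CR_j(U)$ for the conformal radius of $z_j$ in its component, and $G_{ij}(U)$ for the Green function between $z_i$ and $z_j$. It vanishes between different components, and
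\[
G_\HH(z,w)=\log\frac{|z-\bar w|}{|z-w|}=\log\coth\frac{d(z,w)}2,
\]
where $d$ is the hyperbolic distance.

Fix $\alpha$ with $\max_j\Delta_j<\alpha<1/2$, and fix $G_0\ge\max_{i\ne j}G_{ij}(D)$. Then $G_{ij}(U)\le G_0$ for every $U\subset D$. Unless stated otherwise, constants in Sections~\ref{s.prelim}--\ref{s.proof} depend only on $n$, the $\theta_j$, $\alpha$ and $G_0$.

For a Loewner chain $\partial_tg_t=2/(g_t-W_t)$ in $\HH$, put $p_j(t)=\im g_t(z_j)/|g_t(z_j)-W_t|^2$. Differentiation gives Hadamard's formulas
\begin{equation}\label{e.Had}
d\log\CR_j=-4p_j^2\,dt,\qquad dG_{ij}=-4p_ip_j\,dt.
\end{equation}
For chordal $\sle_4$, where $W=2B$, the angle $u_j=\arg(g_t(z_j)-W_t)$ satisfies
\begin{equation}\label{e.angle}
du_j=2p_j\,dB.
\end{equation}
It tends to $\pi$ or to $0$ according as $z_j$ is to the left or to the right of the curve.

\subsection{The nested $\cle_4$.}
This is a conformally invariant collection of disjoint simple loops that do not touch the boundary. In the unit disc, only finitely many of them have diameter above a given size. We use three facts.

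\begin{enumerate}[(C1)]
\item \emph{Conformal radii} \cite{SSW}. The increments of $-\log\CR$ along the loops around a fixed point are i.i.d., with Laplace transform $1/\cosh(\pi\sqrt{2s})$.

\item \emph{Restriction} \cite{SW}. Remove from the domain a crosscut, and all loops that meet it together with their interiors. Given the removed set, the loops in the remaining components form independent nested $\cle_4$.

\item \emph{Exploration} \cite{She,SW,WW}. In $\HH$, the ensemble can be coupled with the symmetric $\sle_4(-2)$ Loewner chain. Its driving function $W$ and force point $O$ are continuous and start at $0$, and $(W-O)/2$ is a Brownian motion. During each excursion of $W-O$, the chain is a time-changed chordal $\sle_4$ from $W$ to $O$, and it traces an outermost loop. Condition on the chain up to a stopping time at which $W=O$. Then the loops in the unbounded complementary component, and those inside each traced loop, form independent nested $\cle_4$. All other loops lie in the hull.
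\end{enumerate}

\subsection{The one-point function.}
For $U\subset D$, sample independent nested $\cle_4$ in its components, and set
\begin{align*}
S_\eps(U)&=\frac{\E[X_\eps]}{\prod_jb_j\eps_j^{\Delta_j}},\\
\Err(U)&=\prod_j\CR_j(U)^{-\Delta_j}\sum_j\min\Big\{1,\Big(\frac{\eps_j}{\CR_j(U)}\Big)^{\alpha-\Delta_j}\Big\}.
\end{align*}

\begin{lemma}\label{l.one}
If $n=1$, then $|S_\eps(D)-\CR_1(D)^{-\Delta_1}|\le C\,\Err(D)$ for all $\eps_1>0$.
\end{lemma}

\begin{proof}
The case $\eps_1>\CR_1(D)$ is trivial. Otherwise $\E[X_\eps]=f(t)$, where $t=\log(\CR_1(D)/\eps_1)$. Here $f(t)=\E[w^{N(t)}]$, with $w=\cos2\pi\theta_1$ and $N$ the renewal process of (C1). Its Laplace transform is
\[
\int_0^\infty e^{-st}f(t)\,dt=\frac1s-\frac{1-w}{s\,(\cosh(\pi\sqrt{2s})-w)}.
\]
The poles are the points $-2(k\pm\theta_1)^2$ with $k\in\Z$. The only one with real part at least $-\alpha$ is $-\Delta_1$, and its residue is $b_1$. The second term decays rapidly on vertical lines. Shifting the inversion contour to $\re s=-\alpha$ gives $f(t)=b_1e^{-\Delta_1t}+O(e^{-\alpha t})$.
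\end{proof}

\section{The tau function of a unitary representation}\label{s.tau}

In this section the points lie in $\HH$, until Subsection~\ref{ss.cont}. When they move, $\rho$ is transported along with them. Constants depend on a lower bound for the mutual hyperbolic distances, but not otherwise on the configuration or on $\rho$.

\subsection{The Riemann--Hilbert problem.}

\begin{proposition}\label{pr.RH}
There is a multivalued holomorphic function $Y:\HH\setminus\{z_1,\dots,z_n\}\to\mathrm{SL}_2(\C)$ with the following properties.
\begin{enumerate}[(i)]
\item It has monodromy $\rho$, acting on the right.
\item Near $z_j$, each branch equals $H(\zeta)(\zeta-z_j)^{\Theta}$, where $H$ is holomorphic and invertible and $\Theta$ is Hermitian with eigenvalues $\pm\theta_j$.
\item It extends continuously to $\R\cup\{\infty\}$, with values in $\SU(2)$.
\end{enumerate}
It is unique up to left multiplication by a constant in $\SU(2)$, and in operator norm
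\begin{equation}\label{e.max}
\log\|Y(\zeta)^{\pm1}\|\le\sum_j\theta_j\,G_\HH(\zeta,z_j).
\end{equation}
\end{proposition}

\begin{proof}
Work in the unit disc. Holomorphic vector bundles on a disc are trivial, so there is a function $Y_0$ satisfying (i) and (ii) on a slightly larger disc. The matrix $Y_0Y_0^*$ is single-valued and positive definite on the unit circle. By the factorization theorem for positive loops \cite[Chapter 8]{PS}, it equals $PP^*$ there, with $P$ holomorphic and invertible up to the boundary. Then $Y=P^{-1}Y_0$ is unitary on the circle. Its determinant is holomorphic, has no zero and has modulus one on the circle. So it is a constant, which we normalize to one.

Since $\theta_j<1/2$, the monodromy $e^{2\pi i\Theta}$ determines $\Theta$. Hence the quotient $E=Y\tilde Y^{-1}$ of two solutions is holomorphic and single-valued. The maximum principle gives $\|E^{\pm1}\|\le1$, so $E$ is unitary and therefore constant.

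Finally, $\|Y\|=\|Y^{-1}\|$ is single-valued. The difference of the two sides of \eqref{e.max} is subharmonic away from the points, bounded above, and zero on the boundary. So it is non-positive.
\end{proof}

Extend $Y$ by the reflection $Y(\bar\zeta)=(Y(\zeta)^*)^{-1}$. Write $x_1,\dots,x_{2n}$ for the points $z_j$ and $\bar z_j$, and $\theta_a$ for the exponent at $x_a$. Then
\[
A(\zeta):=Y'(\zeta)Y(\zeta)^{-1}=\sum_a\frac{A_a}{\zeta-x_a},\qquad \Tr A_a=0,\qquad\sum_aA_a=0.
\]
Define $H_a$ by
\begin{equation}\label{e.Ward}
\frac12\Tr A(\zeta)^2=\sum_a\Big(\frac{\theta_a^2}{(\zeta-x_a)^2}+\frac{H_a}{\zeta-x_a}\Big).
\end{equation}
We use the classical local theory of isomonodromic deformations \cite{JMU}, together with uniqueness in Proposition~\ref{pr.RH}. Normalize a branch by $Y(\infty)=\mathrm{Id}$. Then $Y$ depends real-analytically on the points, it satisfies
\begin{equation}\label{e.Schl}
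\partial_{x_a}Y(\zeta)=-\frac{A_a}{\zeta-x_a}\,Y(\zeta),
\end{equation}
and the form $\sum_aH_a\,dx_a$ is closed. A \emph{tau function} is a solution of $d\log\tau=\sum_aH_a\,dx_a$. By reflection symmetry this form is real. We work with the closed form
\[
\beta=\sum_aH_a\,dx_a+\sum_j\Delta_j\,d\log\im z_j.
\]

The left side of \eqref{e.Ward} is $O(\zeta^{-4})$ at infinity. So $\sum_a(H_av(x_a)+\theta_a^2v'(x_a))=0$ for each quadratic polynomial $v$. This says that $\beta$ vanishes along the orbits of the M\"obius group of $\HH$. Being closed, it is also invariant under that group. In particular $\beta=0$ when $n=1$.

\subsection{Locality.}
We need the following form of the Schwarz--Pick lemma. Let $E$ be holomorphic on the hyperbolic disc of radius one about $\zeta$, with $\|E^{\pm1}\|\le e^\eta$ and $\eta$ bounded. Then
\begin{equation}\label{e.SP}
\|E(\zeta)^{-1}E'(\zeta)\|\le C\eta/\im\zeta.
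\end{equation}
Indeed, for a unit vector $v$, the function $\langle v,E(\zeta)^{-1}E(\cdot)v\rangle$ is bounded by $e^{2\eta}$ and equals one at $\zeta$. So its derivative there is $O(\eta/\im\zeta)$. The norm of a matrix is at most twice its numerical radius, which gives \eqref{e.SP}.

Write $|\beta|_j$ for the hyperbolic norm of the component of $\beta$ in the variable $z_j$.

\begin{lemma}\label{l.loc}
Suppose that the points $(z_j)_{j\in I}$ lie in a hyperbolic disc, and that all other points are at distance at least $R>0$ from it. Let $\beta_I$ be the form associated with $(z_j)_{j\in I}$ and the restriction of $\rho$ to that disc. Then
\[
|\beta-\beta_I|_j\le Ce^{-R/2}\qquad(j\in I).
\]
In particular, $|\beta|_j\le Ce^{-R/2}$ if $z_j$ is at distance at least $R$ from all other points.
\end{lemma}

\begin{proof}
By \eqref{e.max} and Cauchy's estimate, $\|A\|\le C/\im z_j$ on a small hyperbolic circle of fixed radius about $z_j$. So the residues of $A$ are bounded, and so is $|\beta|_j$. The same holds for the solution $Y_I$ of the smaller problem. We may thus assume $R\ge2$.

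Let $B$ be the disc enlarged by $R/2$. On $B$ the functions $Y$ and $Y_I$ have the same monodromy, so $E=YY_I^{-1}$ is holomorphic there. By \eqref{e.max}, $\log\|E^{\pm1}\|\le Ce^{-R/2}$ on $\partial B$, and hence in $B$. With $A_I=Y_I'Y_I^{-1}$ we have
\[
\tfrac12\Tr A^2-\tfrac12\Tr A_I^2=\Tr(E^{-1}E'A_I)+\tfrac12\Tr\big((E^{-1}E')^2\big).
\]
By \eqref{e.SP}, the residue of the right side at $z_j$ is $O(e^{-R/2}/\im z_j)$. This is the first claim. The second is the case $I=\{j\}$.
\end{proof}

\subsection{Normalization.}
The points can be sent to the boundary in many homotopically different ways. We must check that they all lead to the same normalization of $\tau$.

Let $z_j$ be an extreme point of the hyperbolic convex hull of the configuration. An \emph{exit ray} at $z_j$ is a unit-speed geodesic ray $r$ from $z_j$ whose nearest-point projection on the hull is $z_j$. The exit rays at $z_j$ form a connected set. Each makes an angle at least $\pi/2$ with the segment from $z_j$ to any $z_i$, so
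\begin{equation}\label{e.ray}
d(r(t),z_i)\ge\max\{t,d(z_j,z_i)\}\qquad(i\ne j).
\end{equation}
Let $\int_r\beta$ be the integral of $\beta$ as $z_j$ runs along $r$. By Lemma~\ref{l.loc} it is bounded by a constant, and its tail beyond time $t$ is $O(e^{-t/2})$. Restricting $\rho$ to $\HH\setminus r$ defines a representation $\rho^r$ for the remaining points.

\begin{proposition}\label{pr.norm}
There are M\"obius invariant functions $L(z;\rho)$, equal to zero for $n\le1$, such that $dL=\beta$ and such that, for every exit ray $r$ at $z_j$,
\begin{equation}\label{e.rec}
L(z;\rho)=L\big((z_i)_{i\ne j};\rho^r\big)-\int_r\beta.
\end{equation}
Moreover $|L|\le C$.
\end{proposition}

\begin{proof}
We induct on $n$. Denote the right side of \eqref{e.rec} by $L^r$.

Consider a smooth path of configurations, each equipped with an exit ray at its $j$-th point. After applying M\"obius maps, which change neither $L^r$ nor the integral of $\beta$, we may assume that the ray is fixed. Now move $z_j$ to $r(t)$ and use that $\beta$ is closed. As $t\to\infty$, Lemma~\ref{l.loc} shows that the part of $\beta$ in the other variables converges to the form for $n-1$ points. So the increment of $L^r$ along the path is the integral of $\beta$. For a constant path, this shows that $L^r$ does not depend on the exit ray at $z_j$. Since extreme points stay extreme under small perturbations, it also shows that $dL^r=\beta$.

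Next let $r,r'$ be exit rays at two different points. Projection on a convex set is a contraction, so the two rays stay at positive distance. Their endpoints are therefore distinct, and $d(r(t),r'(s))\ge t+s-C'$ for some $C'$. Let $F(t,s)$ be the integral of $\beta$ as the two points move to $r(t)$ and $r'(s)$. By Lemma~\ref{l.loc}, $\partial_tF=O(e^{-t/2})$ and $\partial_sF=O(e^{-s/2})$, each uniformly in the other variable. So both iterated limits of $F$ exist and equal the same number $F_\infty$. By the induction hypothesis, $L^r$ and $L^{r'}$ both equal $L''-F_\infty$, where $L''$ is the value of $L$ for the remaining $n-2$ points.

Thus \eqref{e.rec} defines $L$ unambiguously. The bound follows by iterating \eqref{e.rec}.
\end{proof}

\subsection{Definition and continuity.}\label{ss.cont}
For a simply connected $U$ containing the points, and a conformal map $\varphi:U\to\HH$, define
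\[
\tau_U(z;\rho)=\prod_j\CR_j(U)^{-\Delta_j}\ e^{L(\varphi(z);\,\rho\circ\varphi^{-1})}.
\]
In $\HH$ this is a tau function. For a general $U\subset D$, let $\tau(U)$ be the product of these quantities over the components. Proposition~\ref{pr.norm} gives
\begin{equation}\label{e.taubound}
0<\tau(U)\le C\prod_j\CR_j(U)^{-\Delta_j}.
\end{equation}

\begin{proposition}\label{pr.cont}
Let $U_k,U\subset D$. Suppose that, for each $j$, the component of $z_j$ in $U_k$ converges to its component in $U$, in the Carath\'eodory sense seen from $z_j$. Then $\tau(U_k)\to\tau(U)$.
\end{proposition}

\begin{proof}
The conformal radii converge. Uniformize a component of $U_k$, and group its points according to their component in $U$. Each group converges modulo M\"obius maps, together with its representation, and the distances between groups tend to infinity. So it suffices to prove that
\begin{equation}\label{e.fact}
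L(z)-\sum_IL\big((z_j)_{j\in I}\big)\longrightarrow0
\end{equation}
whenever the points form groups $I$ of bounded diameter whose mutual distances diverge.

We induct on $n$. Take an exit ray $r$ for the whole configuration, at a point of some group $I$. It is also an exit ray for that group. On any bounded time interval, $\beta-\beta_I$ tends to zero along $r$, by Lemma~\ref{l.loc}. The tails of both integrals are $O(e^{-t/2})$. Hence $\int_r\beta-\int_r\beta_I\to0$. By \eqref{e.ray} the ray stays far from the other groups, so cutting along it does not change their representations. Apply \eqref{e.rec} and the induction hypothesis.
\end{proof}

When all groups are singletons, \eqref{e.fact} is the normalization announced in the Introduction.

\section{A thin exploration of the loops}\label{s.expl}

Let $n\ge2$. Our goal is the following statement. We write $\CR_j^\infty$ for the decreasing limit of $\CR_j(D_k)$.

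\begin{proposition}\label{pr.expl}
There is an exploration of $\Gamma$ that produces open sets $D=D_0\supset D_1\supset\cdots$ containing the marked points, and at most one loop $\ell_k$ at step $k$, with the following properties. We put $\chi(\ell_k)=1$ if there is no such loop.
\begin{enumerate}[(i)]
\item Given the first $k$ steps, the loops in $D_k$ form independent nested $\cle_4$ in its components. Any other loop that surrounds a marked point is one of $\ell_1,\dots,\ell_k$.
\item The sequence $\chi(\ell_1)\cdots\chi(\ell_k)\,\tau(D_k)$ is a martingale.
\item $\E\big[\prod_j(\CR_j(D)/\CR_j^\infty)^{\alpha}\big]\le C$.
\item The exploration stops as soon as the points are not all in one component. Almost surely, either this happens or $\min_{i\ne j}G_{ij}(D_k)\to0$.
\end{enumerate}
\end{proposition}

\subsection{One step of the exploration.}\label{ss.step}
Let $U$ be simply connected. Choose a conformal map from $U$ to $\HH$ that sends the marked points to $w_1,\dots,w_n$, with $|w_j|\ge10$. Put $p_j=\im w_j/|w_j|^2$. Run the chain of (C3), and let $U_t\subset U$ correspond to the unbounded component of the complement of its hull. There are two phases.

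The \emph{first phase} lasts until
\[
T=1\wedge\inf\{t:\ |W_t|\vee|O_t|=1\}.
\]
For $t\le T$ and $|w|\ge10$, the Loewner equation gives $|g_t(w)-w|\le1$ and $\im g_t(w)\asymp\im w$. So no marked point is swallowed, and $p_j(t)\asymp p_j$ with absolute constants. Fix an absolute $t_0>0$ such that $\Pp(T\ge t_0)\ge1/2$.

In the \emph{second phase} we complete the current excursion, if there is one. This is a chordal $\sle_4$ in $U_T$, and it closes a loop $\ell$. Let $U'$ be the union of those components of its complement in $U_T$ that contain marked points. If $W_T=O_T$, put $U'=U_T$ and $\chi(\ell)=1$. By (C3), such steps satisfy property (i).

\subsection{Integrability.}
Set
\[
h(u)=\frac{\cos\big(\sqrt{2\alpha}\,(u-\pi/2)\big)}{\cos\big(\sqrt{2\alpha}\,\pi/2\big)},\qquad u\in[0,\pi].
\]
Since $\alpha<1/2$, there is $b<\infty$ such that $1\le h(u)\le1+b\sin u$ and $|h'|\le b$. Define
\[
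V(U)=\prod_j\CR_j(U)^{-\alpha}\ \exp\Big(b^2\sum_{i<j}G_{ij}(U)\Big).
\]

\begin{lemma}\label{l.cost}
There is $C_1$, depending only on $\alpha$, such that
\[
\E\big[V(U')\,\big|\,\text{first phase}\big]\le V(U)\exp\Big(C_1\sum_jp_j\Big).
\]
\end{lemma}

\begin{proof}
By \eqref{e.Had}, the first phase multiplies $V$ by at most $\exp(C\sum_jp_j^2)$.

For the second phase, send $O_T$ to infinity and use the angles $u_j$ of \eqref{e.angle}. Since $h''=-2\alpha h$, each $\CR_j^{-\alpha}h(u_j)$ is a local martingale. The covariation of the logarithms of two of them is at most
\[
4b^2p_i(t)p_j(t)\,dt=-b^2\,dG_{ij}.
\]
Hence $V\prod_jh(u_j)$ is a positive supermartingale. At the start of this phase, $\sin u_j$ is at most $\pi$ times the harmonic measure of $[-1,1]$ seen from $g_T(w_j)$. So it is at most $Cp_j$. Fatou's lemma and the bounds on $h$ conclude the proof.
\end{proof}

\subsection{The martingale.}

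\begin{lemma}\label{l.mart}
We have $\E[\chi(\ell)\,\tau(U')]=\tau(U)$.
\end{lemma}

\begin{proof}
Let $Y_t$ solve the problem of Proposition~\ref{pr.RH} for the points $g_t(w_j)$. Put
\[
M_t=\tau(U_t)\cdot\tfrac12\Tr\big(Y_t(W_t)Y_t(O_t)^{-1}\big),
\]
where $Y_t$ is continued along the segment from $O_t$ to $W_t$. The second factor is conformally invariant and lies in $[-1,1]$.

\emph{During an excursion.} Use coordinates in which $O=\infty$ and $W=2B$, and normalize $Y_t(\infty)=\mathrm{Id}$. The poles move by $dx_a=2\,dt/(x_a-W)$. By \eqref{e.Ward} and conformal covariance,
\[
d\log\tau(U_t)=\sum_a\Big(\frac{2H_a}{x_a-W}-\frac{2\theta_a^2}{(x_a-W)^2}\Big)dt=-\Tr A(W)^2\,dt.
\]
By \eqref{e.Schl} and It\^o's formula, the drift of $Y_t(W_t)$ is
\[
2(A'+A^2)Y-2A'Y=2A^2Y=(\Tr A^2)\,Y,
\]
because $A$ is a traceless $2\times2$ matrix. The two drifts cancel, so $M$ is a local martingale. This computation is the one behind \cite{Dub}.

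\emph{The first phase.} On $[0,T]$, the function $\tau(U_t)$ is bounded and Lipschitz in $t$. Since $\Tr A=0$, the second factor of $M_t$ is $1+O((W_t-O_t)^2)$. The constants here are deterministic, and may depend on the $w_j$.

Fix $\eta>0$. Split $[0,T]$ into intervals on which $|W-O|$ goes from $0$ to $\eta$, and intervals on which it returns to $0$. On the latter, $M$ is a bounded martingale. On an interval $J$ of the former kind, its increment is at most $C|J|$ plus $C$ times the final value of $(W-O)^2$. As $(W-O)^2-4t$ is a martingale, this bound has expectation at most $C\,\E|J|$. The total length of these intervals is at most the time spent with $|W-O|\le\eta$ before time one. It tends to zero with $\eta$. Hence $\E[M_T]=M_0=\tau(U)$.

\emph{The second phase.} By \eqref{e.taubound}, $|M_t|\le C\prod_j\CR_j(U')^{-\Delta_j}$, which is integrable by Lemma~\ref{l.cost}. By Proposition~\ref{pr.cont}, $\tau(U_t)\to\tau(U')$ as the loop closes. It remains to prove that the second factor tends to $\chi(\ell)$.

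Again put $O=\infty$. By symmetry, assume that the arc along which $Y_t$ is continued is $(-\infty,W_t)$. The inside of $\ell$ is then to the left of the curve. Close this arc with the vertical ray above $W_t$. All angles $u_j$ tend to $0$ or $\pi$, so the ray is eventually far from all points. By \eqref{e.max}, \eqref{e.SP} and Harnack's inequality,
\[
\int_0^\infty\|A(W_t+iy)\|\,dy\le C\sum_j\int_0^\infty G_\HH\big(W_t+iy,\,g_t(z_j)\big)\frac{dy}y\le C\sum_j\sin u_j\longrightarrow0.
\]
So the parallel transport along the ray tends to the identity. The second factor is therefore equal, up to $o(1)$, to the weight $\chi$ of the closed contour.

Take a closed Jordan domain $K$ inside $\ell$ whose interior contains all marked points surrounded by $\ell$. By Harnack's inequality, the angle tends to $\pi$ uniformly on $K$. So for large $t$ the contour surrounds $K$ and no other marked point. Thus the contour and $\ell$ are both homotopic to $\partial K$ in the punctured domain, and they have the same weight.
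\end{proof}

\subsection{Starting at a neck.}
We now choose the conformal map in Subsection~\ref{ss.step}. Put $g=\min_{i\ne j}G_{ij}(U)$. Relabel the points so that $g=G_{12}(U)$, and let $d$ be the hyperbolic distance between $z_1$ and $z_2$. Since $g\le G_0$, we have $g\asymp e^{-d}$. Put $d'=\max\{d,1\}$ and $\nu=1/(4n)$.

Map $U$ to $\HH$ so that $z_1$ and $z_2$ go to $ie^{-s}$ and $ie^{d-s}$. Let $\zeta_j$ be the image of $z_j$. We can choose $s\in[0,d']$ so that
\begin{equation}\label{e.neck}
\big|\log|\zeta_j|\big|\ge\nu d'\qquad\text{for all }j,
\end{equation}
since the excluded values of $s$ have measure at most $d'/2$. With $c_n=1-e^{-\nu}$, we then have $|\zeta_j-1|\ge c_n\max\{1,|\zeta_j|\}$. Put $R=\max\{10,4nC_1\}$, and use the coordinate
\[
w=R(\zeta-1)/c_n.
\]
Then $|w_j|\ge R$ and $p_j\le C\min\{|\zeta_j|,|\zeta_j|^{-1}\}$. Consequently
\begin{equation}\label{e.p}
C_1\sum_jp_j\le\min\Big\{\frac14,\,C_2\,g^\nu\Big\},\qquad
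p_1p_2=\frac{(c_n/R)^2}{4\cosh s\,\cosh(d-s)}\ge c\,g.
\end{equation}
The first inequality bounds the cost of a step. The second ensures that the step makes progress.

\begin{proof}[Proof of Proposition~\ref{pr.expl}]
Iterate this step until the points are separated. Property (i) was noted above, and (ii) is Lemma~\ref{l.mart}.

Write $g_k=\min_{i\ne j}G_{ij}(D_k)$. By \eqref{e.Had} and \eqref{e.p}, there is $c_1>0$ such that $g_{k+1}^\nu\le(1-c_1)g_k^\nu$ whenever $T\ge t_0$ at step $k+1$. This event has conditional probability at least $1/2$, which proves (iv).

For (iii), put $\Lambda=4C_2/c_1$ and $Z_k=V(D_k)\exp(\Lambda g_k^\nu)$. Lemma~\ref{l.cost} and \eqref{e.p} give
\[
\E[Z_{k+1}\mid\text{first $k$ steps}]\le Z_k\,\exp\Big(\frac{\min\{1,x\}}4\Big)\,\frac{1+e^{-x}}2,\qquad x=\Lambda c_1g_k^\nu.
\]
Since $(1+e^{-x})/2\le\exp(-\min\{1,x\}/4)$, the sequence $Z_k$ is a supermartingale. Now $Z_0\le C\prod_j\CR_j(D)^{-\alpha}$ and $Z_k\ge\prod_j\CR_j(D_k)^{-\alpha}$. Monotone convergence gives (iii).
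\end{proof}

\section{Proof of Theorem~\ref{th.CLE}}\label{s.proof}

\subsection{Set-up of the induction.}
We prove the stronger statement that, for all $\eps\in(0,\infty)^n$,
\begin{equation}\label{e.main}
|S_\eps(D)-\tau(D)|\le C\,\Err(D).
\end{equation}
For $n=1$ this is Lemma~\ref{l.one}. Let $n\ge2$ and assume \eqref{e.main} for fewer points. Both $S_\eps$ and $\tau$ are products over components. Using \eqref{e.taubound}, we get
\begin{equation}\label{e.sep}
|S_\eps(U)-\tau(U)|\le C\,\Err(U)\quad\text{if $U$ separates the marked points.}
\end{equation}

Run the exploration of Proposition~\ref{pr.expl}. By (iii), all $\CR_j^\infty$ are almost surely positive. Let $D_\infty$ be the union of the components of the interior of $\bigcap_kD_k$ that contain marked points. Then $D_k$ converges to $D_\infty$ in the sense of Proposition~\ref{pr.cont}. By (iv), $D_\infty$ separates the points.

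\subsection{Closing the neck.}

\begin{lemma}\label{l.close}
For fixed $\eps$, almost surely,
\[
\limsup_{k\to\infty}|S_\eps(D_k)-\tau(D_k)|\le C\,\Err(D_\infty).
\]
\end{lemma}

\begin{proof}
If the exploration stops, this is \eqref{e.sep}. Otherwise $g_k\to0$, and we regard the sequence $(D_k)$ as deterministic. In the coordinate $\zeta$ of \eqref{e.neck}, each marked point satisfies $|\zeta_j|\le1/M_k$ or $|\zeta_j|\ge M_k$, where $M_k\to\infty$. Both cases occur.

Sample a nested $\cle_4$ in $D_k$, and apply (C2) to the crosscut $|\zeta|=1$. Let $D_k^*$ be the remaining open set. In the coordinate $\zeta$, the law of the removed set does not depend on $k$. That set is almost surely bounded and at positive distance from $0$. So the event $E_k$ that it lies in $\{M_k^{-1/2}<|\zeta|<M_k^{1/2}\}$ has probability tending to one.

On $E_k$, no removed loop surrounds a marked point. Since $|X_\eps|\le1$ and $\eps$ is fixed,
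\[
S_\eps(D_k)=\E[S_\eps(D_k^*)\mathbf 1_{E_k}]+o(1).
\]
Also on $E_k$, the set $D_k^*$ separates the points, so \eqref{e.sep} applies to it. It is contained in $D_k$, and it contains hyperbolic discs of diverging radius about the marked points. Hence any sequence of such sets converges to $D_\infty$. By Proposition~\ref{pr.cont}, both $\tau(D_k^*)$ and $\tau(D_k)$ tend to $\tau(D_\infty)$, uniformly on $E_k$. Likewise $\Err(D_k^*)\to\Err(D_\infty)$. The lemma follows.
\end{proof}

\subsection{End of the proof.}
Let $\chi_k=\chi(\ell_1)\cdots\chi(\ell_k)$. Let $\chi_k^\eps$ be the same product without the loops omitted from $X_\eps$. Properties (i) and (ii) give
\[
S_\eps(D)=\E[\chi_k^\eps\,S_\eps(D_k)],\qquad\tau(D)=\E[\chi_k\,\tau(D_k)].
\]
Both products lie in $[-1,1]$. They agree unless $\CR_j(D_k)<\eps_j$ for some $j$, and in that case $\tau(D_k)\le C\,\Err(D_k)$ by \eqref{e.taubound}. Therefore
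\[
|S_\eps(D)-\tau(D)|\le\E|S_\eps(D_k)-\tau(D_k)|+C\,\E[\Err(D_\infty)].
\]
The variables $|S_\eps(D_k)-\tau(D_k)|$ are dominated by an integrable variable, by \eqref{e.taubound} and (iii). Lemma~\ref{l.close} and the reverse Fatou lemma thus bound the left side by $C\,\E[\Err(D_\infty)]$. Finally,
\[
\Err(D_\infty)\le\Err(D)\prod_j\big(\CR_j(D)/\CR_j^\infty\big)^\alpha,
\]
so (iii) yields \eqref{e.main}. Letting $\eps\to0$ proves Theorem~\ref{th.CLE}.\qed

\section{The four-state Potts model}\label{s.Potts}

From now on $\eps$ is a single number, used as the cutoff at every point. Constants may depend on $D$ and on the points, but not on $\delta$ or $\eps$.

\subsection{Input from the lattice.}
Let $\Pp_\delta$ be the critical random-cluster measure with $q=4$ on $D_\delta$. It is wired in the fixed case and free otherwise. We use the FKG inequality, monotonicity in the boundary conditions, the domain Markov property, and the following two results.

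\begin{enumerate}[(P1)]
\item \emph{Circuits and mixing} \cite{DST,DM}. Given any configuration outside $B(z,4r)\setminus B(z,r/2)$, an open circuit in $B(z,2r)\setminus B(z,r)$ surrounds $z$ with probability at least $c$. The laws of the edges in $B(z,r)$, under any two boundary conditions outside $B(z,2r)$, have density ratio at most $C$.

\item \emph{Scaling limit} \cite{ADHLM}. With free boundary, the loops separating primal from dual clusters converge in law to the nested $\cle_4$ in $D$, macroscopic loops being matched in the uniform distance. The wired case is the same statement for the dual model.
\end{enumerate}

Call a loop, a circuit or a cluster \emph{neutral} if the product of the characters $\sigma^{m_j}$ at the points that it surrounds (or, for a cluster, contains) is trivial. Call a loop \emph{shared} if it surrounds at least two marked points. For a discrete or continuum loop configuration, let $\cN_\eps$ be the following event:
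\begin{enumerate}[(a)]
\item every loop that surrounds $z_j$ and no other marked point has conformal radius less than $\eps$ seen from $z_j$;
\item every shared loop is neutral;
\item the number $d_j$ of shared loops around $z_j$ is even for all $j$ (fixed case), or odd for all $j$ (free case).
\end{enumerate}
On the lattice we also allow $\eps=0$. Then (a) forbids all such loops, and (c) is automatic. So $\cN_0$ says that all loops are neutral. Equivalently, all clusters other than the wired one are neutral. By the Edwards--Sokal coupling,
\begin{equation}\label{e.ES}
\Big\langle\prod_j\sigma^{m_j}(z_j)\Big\rangle_{D_\delta}=\Pp_\delta(\cN_0).
\end{equation}

\subsection{Neutrality and quaternions.}
Write $\chi_s$ and $X_\eps^s$ for the weights and the observable associated with $\rho_s$. Use the index $+$ for $s=(1,\dots,1)$.

\begin{lemma}\label{l.quat}
In the fixed case, $\mathbf 1_{\cN_\eps}=2^{-n}\sum_sX^s_\eps$. In the free case,
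\[
\mathbf 1_{\cN_\eps}=\re(q_{m_1}\cdots q_{m_n})\,2^{-n}\sum_ss_1\cdots s_n\,X_\eps^s.
\]
\end{lemma}

\begin{proof}
The holonomy of a neutral loop is $\pm1$. That of any other loop is one of $\pm\mathbf i,\pm\mathbf j,\pm\mathbf k$, and has trace zero. So $X^s_\eps$ vanishes unless (a) and (b) hold. When they hold,
\[
X_\eps^s=\prod_js_j^{d_j}\prod_{\ell\text{ shared}}\chi_+(\ell).
\]
The average over $s$ then imposes (c). It remains to compute the last product on $\cN_\eps$.

The shared loops cut $D$ into finitely many regions. The depth of a region is the number of shared loops around it. Consider a region that contains no marked point. The holonomy of its outer boundary is the product of the holonomies of its inner boundaries, and all of these are $\pm1$. So the product of $\chi_+$ over its boundary components is one.

Each shared loop borders exactly one region of odd depth and one of even depth. In the fixed case the regions of odd depth contain no marked point, so the product over shared loops is one. In the free case we use the regions of even depth. One of them is bounded by $\partial D$, so the product is $\chi_+(\partial D)=\re(q_{m_1}\cdots q_{m_n})=\pm1$.
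\end{proof}

Let $F$ denote the relevant right-hand side in Theorem~\ref{th.Potts}. Let $\pi_{\delta,\eps}$ be the probability of $\cN_\eps$ for the single point $0$ in the wired unit disc, so that $\pi_{\delta,0}=\pi_\delta$.

For $\eps>0$, the event $\cN_\eps$ involves only finitely many macroscopic loops. Almost surely, no $\cle_4$ loop passes through a marked point or has conformal radius exactly $\eps$. Hence (P2) gives convergence of $\Pp_\delta(\cN_\eps)$ and of $\pi_{\delta,\eps}$. By Lemma~\ref{l.quat} and Theorem~\ref{th.CLE},
\begin{equation}\label{e.meso}
\lim_{\delta\to0}\pi_{\delta,\eps}\underset{\eps\to0}{\sim}\frac4\pi\,\eps^{1/8},\qquad
\lim_{\eps\to0}\lim_{\delta\to0}\frac{\Pp_\delta(\cN_\eps)}{\pi_{\delta,\eps}^{\,n}}=F.
\end{equation}

\subsection{Removing the cutoff.}
We compare $\cN_\eps$ with $\cN_0$ by coupling one-arm conditionings, as is done for percolation in \cite{GPS,Cam}.

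Fix $r\le1/4$ such that the balls $B(z_j,4r)$ are disjoint and contained in $D$. Put $B_j=B(z_j,r)$. Let $\Q$ be the product over $j$ of the laws of the edges in $B_j$ under the wired measure in $B(z_j,1)$.

Wire $\partial B_j$, and let $\cA^j_\eps$ be the event that all the resulting loops around $z_j$ have conformal radius less than $\eps$. For $\eps=0$, it says that $z_j$ is joined to $\partial B_j$. This event is increasing, since the outermost such loop bounds a hole of the boundary cluster. Put $a_\eps=\Q(\cA_\eps^j)$, which does not depend on $j$, and $\cA_\eps=\bigcap_j\cA^j_\eps$.

We have $\cN_\eps\subset\cA_\eps$. Indeed, by (c), the loops in (a) lie in a hole of a primal cluster that is wired or surrounds another marked point. Such a cluster is not contained in $B_j$.

\begin{lemma}\label{l.ratio}
For $\delta<\eps<r/10$,
\[
\Pp_\delta(\cN_\eps)\le Ca_\eps^n\qquad\text{and}\qquad
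\Big|\frac{\Pp_\delta(\cN_\eps)}{a_\eps^n}-\frac{\Pp_\delta(\cN_0)}{a_0^n}\Big|\le C\eps^c.
\]
\end{lemma}

\begin{proof}
Let $\omega$ denote the configuration in $\bigcup_jB_j$, and let $f(\omega)$ be the density of its law under $\Pp_\delta$ with respect to $\Q$. By (P1), $f\le C$. Moreover, $f$ depends on $\omega$ only through the partitions that it induces on the boundary vertices of the balls. Put $f_\eps(\omega)=f(\omega)\,\Pp_\delta(\cN_\eps\mid\omega)$. As $\cN_\eps\subset\cA_\eps$,
\[
\Pp_\delta(\cN_\eps)/a_\eps^n=\Q[f_\eps\mid\cA_\eps],
\]
and the same holds for $\eps=0$. This gives the first bound.

Couple $\omega\sim\Q(\cdot\mid\cA_0)$, $\omega'\sim\Q(\cdot\mid\cA_\eps)$ and $\omega^-\sim\Q$, revealing edges one at a time with common uniform variables. By FKG and monotonicity, $\omega^-$ stays below both $\omega$ and $\omega'$. In each ball, first reveal $B(z_j,2\eps)$, and then follow the dual clusters of $\omega^-$ attached to it. By (P1), except with probability $C\eps^c$, this ends at an open circuit $\gamma^j$ of $\omega^-$ inside $B(z_j,r/2)$. Reveal its interior too.

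The circuit is open in $\omega$ and in $\omega'$. Given the revealed edges, both conditionings reduce to the event that $\gamma^j$ is joined to $\partial B_j$. So we may take $\omega=\omega'$ outside the circuits. They then induce the same boundary partitions, and $f(\omega)=f(\omega')$. Also, $\cN_0$ for $\omega$ and $\cN_\eps$ for $\omega'$ both reduce to the event that all loops outside the circuits are neutral. Hence $f_0(\omega)=f_\eps(\omega')$ when the coupling succeeds, which gives the second bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th.Potts}]
The proof of Lemma~\ref{l.ratio} also applies to one point in the wired unit disc, with the same $r$. It gives
\[
\Big|\frac{\pi_{\delta,\eps}}{a_\eps}-\frac{\pi_\delta}{a_0}\Big|\le C\eps^c.
\]
By monotonicity, $a_\eps$ is at most the probability of $\cA^j_\eps$ under the wired measure in $B_j$. By (P2) and Lemma~\ref{l.one}, the limit of this probability is $O(\eps^{1/8})$. With \eqref{e.meso}, we get $\pi_{\delta,\eps}/a_\eps\ge c$ for small $\eps$ and all $\delta<\delta(\eps)$. We may therefore divide the estimate of Lemma~\ref{l.ratio} by the $n$-th power of this ratio:
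\[
\limsup_{\delta\to0}\Big|\frac{\Pp_\delta(\cN_0)}{\pi_\delta^{\,n}}-\frac{\Pp_\delta(\cN_\eps)}{\pi_{\delta,\eps}^{\,n}}\Big|\le C\eps^c.
\]
Let $\eps\to0$, and use \eqref{e.ES} and \eqref{e.meso}.
\end{proof}

\end{document}
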